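\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\cer}{cer}
\DeclareMathOperator{\cel}{cel}
\DeclareMathOperator{\Sf}{sf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\eul}{eul}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\relind}{rel-ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calA}{\mathcal{A}}
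\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\title{Spectral flow and the exponential rank\\ of homogeneous and simple $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the number of exponentials needed to write a unitary in the identity component of the unitary group of a $C^*$-algebra.
For the $n\times n$ matrices over a finite complex of dimension $d$, with $n\geq2$ and $d\geq 1$, we show that the exponential rank lies between
$\lfloor \frac{d-1}{2n-2}\rfloor+1$ and $\lceil \frac{d-1}{2n-2}\rceil+1+\varepsilon$.
For every positive integer $k$, we then construct a simple unital AH algebra with a unique trace whose exponential rank is $k$ or $k+\varepsilon$.
We also construct one whose exponential rank is infinite.
The lower bounds are formulated in terms of the spectral flow of a loop of unitaries, taken on a Hilbert $C^*$-module so that it has values in $K$-theory.
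One characteristic class of this spectral flow is nilpotent, to an order which depends on the number of exponentials in the loop but not on their lengths.
\end{abstract}

{\small Keywords: Exponential rank, exponential length, spectral flow, Hilbert $C^*$-modules, AH algebras}

\tableofcontents

\parindent=0.0in
\parskip=0.05in

\section{Introduction}

The exponential rank of Phillips and Ringrose~\cite{PR} measures how far the exponential map of a unital $C^*$-algebra $A$ is from being onto.
Every element of $U_0(A)$, the identity component of the unitary group, is a finite product of exponentials $e^{ih}$ with $h=h^*\in A$.
One writes $\cer(A)\leq k$ if $k$ factors always suffice, and $\cer(A)\leq k+\varepsilon$ if the products of $k$ exponentials are dense in $U_0(A)$.
This defines an element $\cer(A)$ of the ordered set $\{1<1+\varepsilon<2<2+\varepsilon<\cdots<\infty\}$.
We refer to \cite{PSurvey} for a survey, and to \cite{Ringrose} for the related notion of exponential length.

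The bound $\cer(A)\leq 1+\varepsilon$ has been established for many algebras.
These include purely infinite simple algebras~\cite{PInfinite}, algebras of real rank zero~\cite{Lin93}, simple inductive limits of sums of matrix algebras over spaces of bounded dimension~\cite{PReduction}, and simple $\mathcal{Z}$-stable algebras of rational tracial rank at most one~\cite{Lin14}.
See also \cite[\S11]{ELN} for a recent computation for reduced free products.

In the other direction, Phillips~\cite{PHow} showed that $\cer\big(C(X,M_n)\big)$ tends to infinity with the dimension $d$ of a manifold $X$ when $n\geq2$ is fixed.
His argument compares the homology of the loop space of $SU(n)$ with the dimension of a space of tuples of matrices, which leads to a lower bound of order $d/n^2$.
He also showed that the rank is finite, and at most $4$ once $n$ is large enough compared with $d$.
To our knowledge, two basic questions have remained open since this work.
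How does $\cer\big(C(X,M_n)\big)$ grow as a function of $d$ and $n$?
Can a \emph{simple} $C^*$-algebra have exponential rank larger than $1+\varepsilon$, or even infinite exponential rank?
In this paper we answer the first question up to an additive error of at most $1+\varepsilon$, and we answer the second affirmatively.

We formulate our lower bounds in terms of spectral flow, as treated by Bourne, Carey, van den Dungen and Rennie~\cite{BCDR}.
There, a family of Fredholm operators is regarded as one operator on a Hilbert $C^*$-module, and the spectral flow takes values in the $K$-theory of the coefficient algebra.
It can be computed either globally, through Bott periodicity, or analytically, through relative indices.
We need only the complex case, which goes back to Dai--Zhang~\cite{DZ} and Wahl~\cite{Wahl}.
Over a contractible space, all paths from $1$ to a given unitary have the same spectral flow up to an integer.
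We therefore ask which $K$-theory classes can be the spectral flow of a loop made from few exponentials.

It is natural to try to answer this by estimating lengths, since the spectral flow of a short loop has few non-zero Chern classes (see \S\ref{subsec:length}).
This does not work, because a single exponential $t\mapsto e^{ith}$ can be arbitrarily long.
Instead, we single out one characteristic class of the spectral flow which depends only on the orbit of a single vector.
Our main new observation is that such an orbit can be shortened. Up to a scalar phase, the path $t\mapsto e^{ith}w$ can be deformed to a path of length close to $\pi$ or less, continuously in $h$ and $w$.

The paper is organised as follows.

\paragraph{The crossing class}
In \S\ref{sec:sf} we recall the spectral flow $\Sf(\Gamma)\in K^0(Z)$ of a loop $\Gamma$ of unitaries on a vector bundle over $Z$.
From it we define the \emph{crossing class} $\chi(\Gamma)$, which for a trivial bundle of rank $n$ is a multiple of $\ch_{n-1}(\Sf\Gamma)$.
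If $\chi(\Gamma)^k\neq0$, then in some fibre the orbit of a fixed vector passes through $k$ prescribed points in a prescribed order.
In \S\ref{sec:polygons} we prove the shortening lemma and deduce that $\chi(\Gamma)^k=0$ for suitable loops built from $k$ exponentials.

\paragraph{Homogeneous algebras}
In \S\ref{sec:homogeneous} we prove that, for a finite complex $X$ of dimension $d\geq1$ and for $n\geq2$,
\begin{equation}\label{eq:main}
 \Big\lfloor \frac{d-1}{2n-2}\Big\rfloor+1\ \leq\ \cer\big(C(X,M_n)\big)\ \leq\ \Big\lceil \frac{d-1}{2n-2}\Big\rceil+1+\varepsilon
\end{equation}
(Theorem \ref{thm:homogeneous}).
The same holds for the endomorphism algebra of any vector bundle of rank $n$.
The two bounds agree up to $\varepsilon$ when $d\equiv1 \bmod (2n-2)$.
We do not determine the exact value for other $d$, nor whether the $\varepsilon$ is needed.
For comparison, we show that the supremum of the exponential lengths of null-homotopic maps $X\to SU(n)$ is $\pi d/n$ up to an error of at most $2\pi$.

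\paragraph{Simple algebras}
The crossing class is multiplied by an Euler class when a direct summand is added, so it survives in inductive systems of the kind introduced by Villadsen~\cite{Villadsen}.
In \S\ref{sec:simple} we obtain simple unital AH algebras $A_{(k)}$ and $A_{(\infty)}$, each with a unique trace, such that
\[
 k\leq\cer(A_{(k)})\leq k+\varepsilon,\qquad \cer(A_{(\infty)})=\infty
\]
(Theorem \ref{thm:simple}).
Toms~\cite{Toms} recently constructed a simple AH algebra which is not $K_1$-injective.
That result concerns the set of components of the unitary group, whereas ours concerns the identity component.

\paragraph{Appendix}
The upper bounds rely on Bott's computation of the indices of geodesics in $SU(n)$~\cite{Bott,Milnor}.
Appendix \ref{app:Morse} combines it with a maximum principle in order to shorten a family of paths with varying endpoints.

\subsection*{Notation and conventions}

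\begin{itemize}
\item A \emph{complex} is a finite simplicial complex. Compact smooth manifolds are regarded as complexes. The closed ball of dimension $q$ is $B^q$.
\item Vector bundles are complex and Hermitian, and $S(V)$ is the unit sphere bundle of $V$. Its fibres carry the round metric of diameter $\pi$. Pull-backs along coordinate projections are left implicit.
\item Cohomology has rational coefficients. The Euler class (top Chern class) of $E$ is $\eul(E)$, with $\eul(0)=1$.
\item $A(X,V)$ is the $C^*$-algebra of continuous sections of $\End(V)$ over $X$. The identity component of its group of unitaries with fibrewise determinant one is $SU_0(X,V)$.
\item Paths of unitaries are norm-continuous, and loops are based at $1$. We write $\Gamma*\Gamma'$ for $\Gamma$ followed by $\Gamma'$, and $\overline{\Gamma}$ for the reversed path.
\item The inequality $\cer(A)\geq k+1$ means exactly that the products of $k$ exponentials are not dense in $U_0(A)$.
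\end{itemize}

\section{Spectral flow of loops of unitaries}\label{sec:sf}

In this section, $V$ is a vector bundle of rank $N$ over a complex $Z$.
We first collect standard facts about the spectral flow of a loop of unitaries in $A(Z,V)$, and then introduce the crossing class.

\subsection{Definition and properties}

Consider the Hilbert $C(Z)$-module $L^2(\R/\Z)\otimes C(Z,V)$ and the operator $D=-i\partial_t+\pi$.
This operator is self-adjoint, has compact resolvent, and has spectrum $\pi+2\pi\Z$.
Let $P$ be its positive spectral projection.
A loop $\Gamma$ of unitaries in $A(Z,V)$ acts by multiplication and commutes with $P$ up to a compact operator.

\begin{defn}
The \emph{spectral flow} of $\Gamma$ is
\[
 \Sf(\Gamma):=\relind(\Gamma^*P\Gamma,P)=-\Index(P\Gamma P)\in K_0\big(C(Z)\big)=K^0(Z),
\]
where the Toeplitz operator $P\Gamma P$ acts on the range of $P$.
\end{defn}

For smooth $\Gamma$, this is the spectral flow of the straight line from $D$ to $\Gamma^*D\Gamma$ in the sense of \cite{Wahl} and \cite[\S7]{BCDR}.
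It is homotopy invariant and natural in $Z$.
It is additive under direct sums, pointwise products and concatenation, and the loop $e^{2\pi it}1_V$ has spectral flow $[V]$.

Write $S^2=B_+\cup B_-$, and let $V_\Gamma$ be the bundle over $Z\times S^2$ obtained by identifying a vector $v$ over $Z\times\partial B_+$ with $\Gamma_tv$ over $Z\times\partial B_-$.
Let $H$ be the line bundle over $S^2$ obtained in this way from $e^{2\pi it}$, and put $\sigma=c_1(H)$.
The Toeplitz index inverts the Bott map~\cite{Atiyah}, which means that
\begin{equation}\label{eq:Bott}
 [V_\Gamma]=[V]+\Sf(\Gamma)\otimes\big([H]-1\big)\in K^0(Z\times S^2).
\end{equation}

The following loops will be used to construct unitaries which need many exponentials.

\begin{lemma}\label{lem:test}
Let $1\leq p\leq n-1$ and $m\geq1$. Put $M=(S^{2p})^m$, and let $x_j\in H^{2p}(M)$ be the orientation class of the $j$-th factor.
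\begin{enumerate}
\item There is a loop $\Lambda$ in $C(M,SU(n))$ with $\ch(\Sf\Lambda)=x_1+\cdots+x_m$.
\item There is an embedding $M\subset B^{2pm+1}$ such that every path in $C(M,SU(n))$ starting at $1$ extends to a path in $C(B^{2pm+1},SU(n))$ starting at $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $3\leq 2p+1<2n$, the map $\pi_{2p+1}(SU(n))\to\pi_{2p+1}(U)$ is an isomorphism.
By \eqref{eq:Bott} and Bott periodicity, each generator of $\widetilde K^0(S^{2p})$ is therefore the spectral flow of a loop in $C(S^{2p},SU(n))$.
One of the generators has the orientation class as its Chern character.
Let $\Lambda$ be the product of the pull-backs of the corresponding loop along the $m$ projections.

(2) If $M'\times\R$ embeds as an open subset of $\R^{q+1}$, then $M'\times S^{2p}\times\R\subset M'\times\R^{2p+1}$ embeds as an open subset of $\R^{q+2p+1}$.
By induction, $M\times[-1,1]$ embeds in the interior of $B^{2pm+1}$.
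Extend a path $\Psi$ by $\Psi_t(x,r):=\Psi_{(1-|r|)t}(x)$ on $M\times[-1,1]$, and by $1$ elsewhere.
\end{proof}

\subsection{The crossing class}

\begin{defn}
The \emph{crossing class} of a loop $\Gamma$ is
\[
 \chi(\Gamma):=\sum_{j=0}^{N-1}(-1)^j\,j!\,\ch_j(\Sf\Gamma)\,c_{N-1-j}(V)\in H^{2N-2}(Z).
\]
\end{defn}

Like the spectral flow, $\chi$ is homotopy invariant, natural, and additive under concatenation.
The total Chern class of a $K$-theory class is $\exp\big(\sum_{j\geq1}(-1)^{j-1}(j-1)!\ch_j\big)$.
Since $\sigma^2=0$, Eq.\ \eqref{eq:Bott} gives
\begin{equation}\label{eq:topChern}
 c_N(V_\Gamma)=c_N(V)+\chi(\Gamma)\,\sigma .
\end{equation}
For any further bundle $E$, the Whitney formula then yields
\begin{equation}\label{eq:Whitney}
 \chi(\Gamma\oplus1_E)=\chi(\Gamma)\eul(E).
\end{equation}

For the rest of this section, we assume that $V=\C^2\oplus V'$.
Let $e_1,e_2$ be the standard basis of $\C^2$, and let $S^3$ be its unit sphere.
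Each $a\in S^3$ is a section of $S(V)$, and has a Thom class
\[
 \tau_a\in H^{2N-1}\big(S(V),\,S(V)\setminus a(Z)\big).
\]
A \emph{fibrewise loop} is a continuous map $\gamma\colon Z\times[0,1]\to S(V)$ over $Z$ with $\gamma(z,0)=\gamma(z,1)=e_1$.
For $a\neq e_1$, we define
\[
 y(\gamma):=\gamma^*\tau_a\in H^{2N-1}\big(Z\times[0,1],\,Z\times\{0,1\}\big)\cong H^{2N-2}(Z).
\]
This class is invariant under homotopies of fibrewise loops.
It does not depend on $a$, because $S^3\setminus\{e_1\}$ is path-connected.

\begin{lemma}\label{lem:orbit}
For every loop $\Gamma$ of unitaries in $A(Z,V)$, we have $\chi(\Gamma)=\pm y(\Gamma e_1)$.
\end{lemma}
\begin{proof}
The section $e_1$ of $V_\Gamma$ over $Z\times B_+$ is given by $\gamma=\Gamma e_1$ over $Z\times\partial B_-$.
Hence $c_N(V_\Gamma)$ is the image of the relative Euler class in $H^{2N}(Z\times B_-,Z\times\partial B_-)$.
This is the pull-back of the Thom class of $V$ by any extension of $\gamma$ to a section of the disc bundle.

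Up to sign, the Thom class of $V$ is the coboundary of the image of $\tau_a$ in $H^{2N-1}(S(V))$, since both restrict to the orientation class in each fibre.
So the relative Euler class is, up to sign, the coboundary of $\gamma^*\tau_a$.
Thus $c_N(V_\Gamma)=\pm y(\gamma)\sigma$.
As $c_N(V)=0$, the statement follows from Eq.\ \eqref{eq:topChern}.
\end{proof}

The next lemma expresses the powers of $y(\gamma)$ through ordered crossings.
The classes in its proof are a cohomological form of Chen's iterated integrals~\cite{Chen}.
The principle that high-degree cohomology of a loop space forces long loops is classical, see~\cite{Gromov}.

\begin{lemma}\label{lem:crossing}
Let $\gamma$ be a fibrewise loop, and let $a_1,\ldots,a_k\in S^3\setminus\{e_1\}$ satisfy $a_j\neq a_{j+1}$ for all $j<k$.
If $y(\gamma)^k\neq0$, then there are $z\in Z$ and $t_1<\cdots<t_k$ with $\gamma(z,t_j)=a_j$ for all $j$.
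\end{lemma}
\begin{proof}
Let $\calA\subset(S^3)^k$ be the set of tuples $b$ with $b_j\neq e_1$ and $b_j\neq b_{j+1}$.
It is the complement of finitely many closed submanifolds of codimension $3$, so it is path-connected.
Define $\gamma_j\colon Z\times[0,1]^k\to S(V)$ by $\gamma_j(z,t)=\gamma(z,t_j)$.
For $b\in\calA$, the product
\[
 T(b):=\gamma_1^*\tau_{b_1}\cup\cdots\cup\gamma_k^*\tau_{b_k}
\]
is a cohomology class of $Z\times[0,1]^k$ relative to the complement of the closed set
\[
 K(b):=\{(z,t):\gamma(z,t_j)=b_j\text{ for all }j\}.
\]
Let $\Delta=\{0\leq t_1\leq\cdots\leq t_k\leq1\}$.
By the definition of $\calA$, the set $K(b)$ misses $Z\times\partial\Delta$.
So $T(b)$ restricts to a class $T_\Delta(b)\in H^*(Z\times\Delta,Z\times\partial\Delta)$.
Carrying out this construction along a path in $\calA$ shows that $T_\Delta(b)$ is independent of $b$.

Suppose that the conclusion fails.
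Then $K(a)$ misses $Z\times\Delta$, and hence $T_\Delta(b)=0$ for all $b\in\calA$.
Choose $b$ with pairwise distinct entries.
Cut $[0,1]^k$ into $k!$ simplices according to the order of the coordinates, and let $W$ be the union of their boundaries.
Then $K(b)$ misses $Z\times W$, so $T(b)$ defines a class in $H^*(Z\times[0,1]^k,Z\times W)$.
This group is a direct sum over the $k!$ simplices.
Each component of $T(b)$ equals $\pm T_\Delta(b')$ for a rearrangement $b'$ of $b$, and so vanishes.
Therefore the image of $T(b)$ in
\[
 H^{k(2N-1)}\big(Z\times[0,1]^k,\,Z\times\partial[0,1]^k\big)\cong H^{k(2N-2)}(Z)
\]
is zero. This image is $\pm y(\gamma)^k$, a contradiction.
\end{proof}

\section{Exponential polygons}\label{sec:polygons}

Given self-adjoint elements $h_1,\ldots,h_k$, their \emph{exponential polygon} is the concatenation of the paths
\[
 t\mapsto e^{ith_j}e^{ih_{j-1}}\cdots e^{ih_1},\qquad t\in[0,1],\quad j=1,\ldots,k.
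\]
In this section we show that, as far as the crossing class is concerned, each side of the polygon has length at most $\pi$.

\subsection{Shortening an orbit}

Let $h$ be a self-adjoint matrix and $w$ a unit vector.
We call the pair $(h,w)$ \emph{centred} if $\langle w,hw\rangle=0$.
The spectral measure of $h$ in the vector $w$ then has mean zero, so it gives positive mass to both $[0,\infty)$ and $(-\infty,0]$.
Consequently, $F(h)w\neq0$ for every function $F$ which has no zeros on one of these two half-lines.

\begin{lemma}[Shortening]\label{lem:shorten}
Let $\Theta,\delta>0$. There is a continuous function $(s,t,\theta)\mapsto F_{s,t}(\theta)\in\C$ on $[0,1]^2\times[-\Theta,\Theta]$ with
\begin{equation}\label{eq:bdry}
 F_{0,t}(\theta)=e^{it\theta},\qquad F_{s,0}(\theta)=1,\qquad F_{s,1}(\theta)=e^{i\theta},
\end{equation}
such that the following hold for every centred pair $(h,w)$ with $\|h\|\leq\Theta$.
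\begin{enumerate}
\item $F_{s,t}(h)w\neq0$ for all $s$ and $t$.
\item The path $t\mapsto F_{1,t}(h)w/\|F_{1,t}(h)w\|$ has length less than $\pi+\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\eta>0$ with $\eta\Theta\leq\frac12$ and $\arcsin(\sqrt2\,\eta\Theta)<\delta$, and put
\[
 f(\theta):=\tfrac12\big(1+\eta\theta+e^{i\theta}\big).
\]
Let $t\mapsto G_t(\theta)$ run linearly from $1$ to $f(\theta)$ for $t\in[0,\frac12]$, and linearly from $f(\theta)$ to $e^{i\theta}$ for $t\in[\frac12,1]$.
Note that $G_t(0)=1$.
We have $2\re f(\theta)\geq\eta\theta>0$ for $\theta>0$.
For $-\Theta\leq\theta<0$ we have
\[
 2\re\big(e^{-i\theta}f(\theta)\big)=1+(1+\eta\theta)\cos\theta\geq-\eta\theta>0 .
\]
Hence $\re G_t(\theta)>0$ on the set $Q_+=\{t\leq\frac12,\ \theta\geq0\}$, and $\re\big(e^{-i\theta}G_t(\theta)\big)>0$ on the set $Q_-=\{t\geq\frac12,\ \theta\leq0\}$.
Using principal powers, define
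\[
 F_{s,t}(\theta):=
 \begin{cases}
  e^{i(1-s)t\theta}\,G_t(\theta)^s, & (t,\theta)\in Q_+,\\[2pt]
  e^{i(1-s)t\theta}\,e^{is\theta}\big(e^{-i\theta}G_t(\theta)\big)^s, & (t,\theta)\in Q_-.
 \end{cases}
\]
Both formulas give $1$ at the common point of $Q_+$ and $Q_-$.
They are also compatible with Eq.\ \eqref{eq:bdry} and with the prescription $F_{1,t}=G_t$.
Together, these define a continuous function on a closed subset of $[0,1]^2\times[-\Theta,\Theta]$, which we extend by Tietze's theorem.

(1) If $t\leq\frac12$, then $F_{s,t}$ has no zeros on $[0,\Theta]$.
If $t\geq\frac12$, it has no zeros on $[-\Theta,0]$.
As $(h,w)$ is centred, $F_{s,t}(h)w\neq0$ in both cases.

(2) Put $w'=e^{ih}w$ and $x=2f(h)w=w+w'+\eta hw$.
The path consists of two great circle arcs.
Its length is the sum of the angle between $w$ and $x$ and the angle between $x$ and $w'$.
Since $\langle w,hw\rangle=0$, we have
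\begin{align*}
 \re\langle w,x\rangle&=1+\re\langle w,w'\rangle\geq0,\\
 \re\langle w',x\rangle&=1+\re\langle w,w'\rangle+\eta\re\langle w+w',hw\rangle\geq-\eta\Theta\,\|w+w'\| .
\end{align*}
With $r=1+\eta\theta\geq\frac12$, we also have
\[
 |r+e^{i\theta}|^2=(r-1)^2+r\,|1+e^{i\theta}|^2\geq\tfrac12|1+e^{i\theta}|^2,
\]
and so $\|w+w'\|\leq\sqrt2\,\|x\|$.
Thus the first angle is at most $\frac\pi2$, and the second is at most $\frac\pi2+\arcsin(\sqrt2\,\eta\Theta)$.
\end{proof}

\subsection{Nilpotence of the crossing class}

If $w$ and $g$ are unitaries with $\|w-g\|<\frac12$, the \emph{short arc} from $w$ to $g$ is the path $t\mapsto\exp\big(t\log(gw^*)\big)w$.
Its length is less than $2\arcsin\frac14$, which is less than $\frac\pi4$.
Let
\[
 C:=\big\{\cos(r)\,e_1+\sin(r)\,e_2:0\leq r\leq\tfrac\pi2\big\}\subset S^3 .
\]

\begin{prop}\label{prop:nilpotent}
Let $V=\C^2\oplus V'$ be a bundle over a complex $Z$, and let $h_1,\ldots,h_k\in A(Z,V)$ be self-adjoint.
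Put $w=e^{ih_k}\cdots e^{ih_1}$, and let $g\in A(Z,V)$ be a unitary with $ge_1=e_2$ and $\|w-g\|<\frac12$.
Let $\Gamma$ be the concatenation of the exponential polygon from $1$ to $w$, the short arc from $w$ to $g$, and a path from $g$ to $1$ along which the image of $e_1$ stays in $C$.
Then $\chi(\Gamma)^k=0$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:orbit}, it suffices to deform $\Gamma e_1$ to a fibrewise loop $\gamma$ with $y(\gamma)^k=0$.

Let $v_j=e^{ih_j}\cdots e^{ih_1}e_1$, with $v_0=e_1$, and define $\mu_j=\langle v_{j-1},h_jv_{j-1}\rangle\in C(Z,\R)$.
Let $\gamma'$ be the orbit of $e_1$ under the exponential polygon of the elements $h_j-\mu_j$.
The $j$-th side of $\gamma'$ starts at a scalar multiple of $v_{j-1}$, so in each fibre it is the orbit of a centred pair.
The orbit of $e_1$ under the original polygon is $e^{i\phi}\gamma'$, where $\phi$ is a continuous real function which runs from $0$ to $\mu=\sum_j\mu_j$.
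By reparametrising the two factors separately, we deform it with fixed endpoints to the path $t\mapsto e^{it\mu}e_1$ followed by $e^{i\mu}\gamma'$.

Choose $\Theta>\max_j\|h_j-\mu_j\|$, and choose $\delta>0$ with $k\delta+2\arcsin\frac14<\frac\pi4$.
Apply the normalised homotopy of Lemma \ref{lem:shorten} to each side of $e^{i\mu}\gamma'$.
It fixes the endpoints of the sides, and it is continuous in $z$ because it is given by functional calculus.
We arrive at a fibrewise loop $\gamma$ which, in each fibre, consists of
\begin{itemize}
\item[(a)] a path in the circle $S^1e_1$;
\item[(b)] a path of length less than $k\pi+\frac\pi4$ from a point of $S^1e_1$ to $e_2$;
\item[(c)] a path in $C$.
\end{itemize}

Now take $a_j=(-1)^{k-j+1}e^{i\pi/4}e_2$ for $j=1,\ldots,k$.
The parts (a) and (c) miss these points.
The distance from $S^1e_1$ to $a_1$ is $\frac\pi2$, consecutive points $a_j$ are antipodal, and the distance from $a_k$ to $e_2$ is $\frac{3\pi}4$.
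A path from $S^1e_1$ to $e_2$ which visits $a_1,\ldots,a_k$ in order therefore has length at least
\[
 \tfrac\pi2+(k-1)\pi+\tfrac{3\pi}4=k\pi+\tfrac\pi4 .
\]
So $\gamma$ does not visit these points in order in any fibre, and Lemma \ref{lem:crossing} gives $y(\gamma)^k=0$.
\end{proof}

\section{The exponential rank of homogeneous algebras}\label{sec:homogeneous}

In this section we prove the inequalities \eqref{eq:main}.
The lower bound is stated with an additional direct summand, as this will be needed in \S\ref{sec:simple}.

\subsection{The lower bound}

\begin{thm}\label{thm:lower}
Let $n\geq2$, $k\geq1$ and $B=B^{k(2n-2)+1}$. There is a unitary $u\in SU_0(B,\C^n)$ with the following property.
Let $E$ be a bundle over a complex $Y$ with $\eul(E)^k\neq0$, and let $c\in U_0\big(A(Y,E)\big)$.
Then
\[
 \|u\oplus c-w\|\geq\tfrac12
\]
for every product $w$ of $k$ exponentials in $A(B\times Y,\C^n\oplus E)$.
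\end{thm}
\begin{proof}
Take $M=(S^{2n-2})^k\subset B$ and $\Lambda$ from Lemma \ref{lem:test}. Then
\[
 \chi(\Lambda)=\pm(n-1)!\,(x_1+\cdots+x_k).
\]
Let $\rho$ be the path in $SU(2)\subset SU(n)$ of real rotations through the angles from $0$ to $\frac\pi2$, so that $\rho_te_1$ runs along $C$ from $e_1$ to $e_2$.
Extend $\Lambda*\rho$ to a path $\Psi$ in $C(B,SU(n))$ starting at $1$, and put $u=\Psi_1$.

Suppose that $\|u\oplus c-w\|<\frac12$ for a product $w$ of $k$ exponentials.
Choose a path $\kappa$ from $c$ to $1$.
Let $\Xi$ be the loop over $B\times Y$ which consists of the exponential polygon from $1$ to $w$, the short arc from $w$ to $u\oplus c$, the path $u\oplus\kappa$, and the path $\overline\Psi\oplus1_E$.
As $B$ is contractible, $\chi(\Xi)=1\times b$ for some $b\in H^*(Y)$.

Over $M\times Y$ we have $\overline\Psi=\overline\rho*\overline\Lambda$.
Up to reparametrisation, the restriction of $\Xi$ is therefore $\Gamma*(\overline\Lambda\oplus1_E)$, where $\Gamma$ satisfies the hypotheses of Proposition \ref{prop:nilpotent} with $g=\rho_1\oplus c$.
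By additivity and Eq.\ \eqref{eq:Whitney},
\[
 \chi(\Gamma)=1\times b\,\pm\,(n-1)!\,(x_1+\cdots+x_k)\times\eul(E).
\]
The K\"unneth component of $\chi(\Gamma)^k$ in $H^{k(2n-2)}(M)\otimes H^*(Y)$ is thus
\[
 \pm\big((n-1)!\big)^k\,k!\;x_1\cdots x_k\times\eul(E)^k\neq0 .
\]
This contradicts Proposition \ref{prop:nilpotent}.
\end{proof}

\subsection{The upper bound}

Let $\xi\in\su(n)$ have eigenvalues $i\theta_1,\ldots,i\theta_n$ with $\theta_1\geq\cdots\geq\theta_n$.
Its \emph{spread} $\spr(\xi):=\theta_1-\theta_n$ is a conjugation-invariant norm on $\su(n)$, and $\|\xi\|\leq\spr(\xi)$.
We call $\xi$ \emph{regular} if $e^\xi$ has distinct eigenvalues.
In that case the geodesic $e^{t\xi}$, $t\in[0,1]$, is non-degenerate, and by \cite[\S23]{Milnor} its Morse index is
\begin{equation}\label{eq:index}
 \ind(\xi)=2\sum_{i<j}\Big\lfloor\frac{\theta_i-\theta_j}{2\pi}\Big\rfloor .
\end{equation}

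\begin{prop}\label{prop:upper}
Let $V$ be a bundle of rank $n\geq2$ over a complex $X$, and let $k\geq1$.
If $\dim X\leq(k-1)(2n-2)+1$, then $\cer\big(A(X,V)\big)\leq k+\varepsilon$.
\end{prop}
\begin{proof}
Let $u\in U_0\big(A(X,V)\big)$.
Taking a logarithm of the determinant along a path from $1$ to $u$, we write $u=e^{i\phi}u'$ with $\phi\in C(X,\R)$ and $u'\in SU_0(X,V)$.
The central factor $e^{i\phi}$ can be absorbed into any exponential, so we may assume that $u\in SU_0(X,V)$.

Suppose that $\xi$ is regular and $\spr(\xi)>2\pi k$.
In the sum \eqref{eq:index}, the pair $(1,n)$ contributes at least $k$.
For each $1<j<n$, the pairs $(1,j)$ and $(j,n)$ together contribute at least $k-1$.
Hence
\[
 \ind(\xi)\geq2k+2(n-2)(k-1)=(k-1)(2n-2)+2>\dim X .
\]
We can therefore apply Proposition \ref{prop:compress} with $\nu=\spr$ and $L=2\pi k$.
For any $\delta>0$, it provides a piecewise smooth path $\Gamma$ from $1$ to $u$ in $SU_0(X,V)$ with
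\[
 \sup_{t,x}\ \spr\big(\Gamma_t^{-1}\dot\Gamma_t(x)\big)<2\pi k+\delta .
\]
Put $T=2\pi k/(2\pi k+\delta)$. Then $\|u-\Gamma_T\|\leq\delta$.
By Lemma \ref{lem:log}, each of the $k$ factors in
\[
 \Gamma_T=\prod_{l=1}^k\Gamma_{(l-1)T/k}^{-1}\,\Gamma_{lT/k}
\]
is an exponential.
\end{proof}

\begin{thm}\label{thm:homogeneous}
Let $V$ be a bundle of rank $n\geq2$ over a complex $X$ of dimension $d\geq1$. Then
\[
 \Big\lfloor \frac{d-1}{2n-2}\Big\rfloor+1\ \leq\ \cer\big(A(X,V)\big)\ \leq\ \Big\lceil \frac{d-1}{2n-2}\Big\rceil+1+\varepsilon .
\]
\end{thm}
\begin{proof}
The upper bound is Proposition \ref{prop:upper}.
For the lower bound, put $k=\lfloor\frac{d-1}{2n-2}\rfloor$. There is nothing to prove if $k=0$.
Otherwise, $X$ contains a ball $B$ of dimension $k(2n-2)+1$, and $V$ is trivial over $B$.
The restriction map $A(X,V)\to C(B,M_n)$ is surjective, so the unitary $u$ of Theorem \ref{thm:lower} lifts to $U_0\big(A(X,V)\big)$.
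Taking $Y$ to be a point and $E=0$, we see that the lift has distance at least $\frac12$ from all products of $k$ exponentials.
\end{proof}

\subsection{Comparison with the exponential length}\label{subsec:length}

The exponential length $\cel(u)$ is the infimum of $\sum_j\|h_j\|$ over all factorisations $u=\prod_je^{ih_j}$.
Scalar functions already make it unbounded, so we consider
\[
 \cel_{SU}(X,V):=\sup\{\cel(u):u\in SU_0(X,V)\}.
\]
This quantity is also controlled by the spectral flow, but through its Chern classes.
The comparison of $D$ with a conjugate of $D$ in the next lemma is in the spirit of Vafa and Witten~\cite{VW}.

\begin{lemma}\label{lem:positive}
Let $R\geq0$ be an integer, and let $\Gamma$ be a smooth loop of unitaries in $A(Z,V)$ with $\sup_t\|\dot\Gamma_t\|<2\pi(R+1)$.
Then both $R[V]+\Sf(\Gamma)$ and $R[V]-\Sf(\Gamma)$ are classes of vector bundles.
\end{lemma}
\begin{proof}
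The loop $U_t=e^{2\pi iRt}\Gamma_t$ has spectral flow $R[V]+\Sf(\Gamma)$.
Work over a point of $Z$, and suppose that $f=Pf$ is a unit vector with $PUf=0$.
Then $f=PU^*(1-P)Uf$ is smooth, because $PU^*(1-P)$ is a smoothing operator.
We have $\langle Df,f\rangle\geq\pi$ and $\langle DUf,Uf\rangle\leq-\pi$.
This is impossible, since
\[
 U^*DU-D=2\pi R-i\Gamma^*\dot\Gamma>-2\pi .
\]
Thus $PUP$ is a family of injective Fredholm operators, and its cokernel is a vector bundle which represents $\Sf(U)$.
For the other sign, replace $\Gamma$ by $\Gamma^*$.
\end{proof}

\begin{thm}\label{thm:length}
Let $V$ be a bundle of rank $n\geq2$ over a complex $X$ of dimension $d\geq1$, and put $m=\lfloor\frac{d-1}2\rfloor$. Then
\[
 2\pi\Big\lceil\frac mn\Big\rceil\ \leq\ \cel_{SU}(X,V)\ \leq\ \frac{2\pi}n\Big(\Big\lfloor\frac d2\Big\rfloor+n-1\Big).
\]
The two bounds coincide when $d\equiv3\bmod 2n$.
\end{thm}
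\begin{proof}
Let $\xi$ be regular with $\ind(\xi)\leq d$.
Replacing $\xi$ by $-\xi$ if necessary, we assume that $\|\xi\|=\theta_1$.
Since $\sum_j(\theta_1-\theta_j)=n\theta_1$, Eq.\ \eqref{eq:index} gives
\[
 \Big\lfloor\frac d2\Big\rfloor\geq\frac{\ind(\xi)}2\geq\frac{n\|\xi\|}{2\pi}-(n-1).
\]
The upper bound now follows from Proposition \ref{prop:compress}, applied to the operator norm.

For the lower bound we may assume that $m\geq1$.
Elements of $SU_0$ are products of exponentials of traceless sections, so they extend from a ball in $X$ to all of $X$.
Restriction does not increase $\cel$, so it suffices to treat $X=B^{2m+1}$ and $V=\C^n$.
Take $M=(S^2)^m$ and $\Lambda$ from Lemma \ref{lem:test}, extend $\Lambda$ to a path $\Psi$ over $X$, and put $u=\Psi_1$.

Let $R=\lceil m/n\rceil-1$, and suppose that $\cel(u)<2\pi(R+1)$.
Then there is a smooth path $\Gamma$ from $1$ to $u$ with speed less than $2\pi(R+1)$ which is constant near its ends.
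The spectral flow of the loop $\Gamma*\overline\Psi$ is an integer $l\in K^0(X)=\Z$.
Over $M$, the path $\Gamma$ is a loop with $\Sf(\Gamma)=\Sf(\Lambda)+l$.
The total Chern classes of $\pm\Sf(\Gamma)$ are therefore $\prod_j(1\pm x_j)$.
So both bundles in Lemma \ref{lem:positive} have $c_m\neq0$.
But one of them has rank $nR-|l|<m$, a contradiction.
\end{proof}

\section{Simple algebras with large exponential rank}\label{sec:simple}

We now pass to inductive limits.
The systems below are those of Villadsen~\cite{Villadsen}, with additional ball factors which carry the unitaries of Theorem \ref{thm:lower}.

\subsection{The inductive systems}

Fix integers $m_i\geq0$ and closed balls $B_i$, possibly of dimension zero, for $i\geq1$.
Put $N_i=2^i$, and let $L_i$ be the hyperplane bundle over $Y_i=\C P^{m_iN_i}$.
Starting from $X_1=B_1$ and $V_1=\C^2$, define
\[
 X_{i+1}=X_i\times Y_i\times B_{i+1},\qquad V_{i+1}=V_i\oplus\big((V_i)_{z_i}\otimes L_i\big).
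\]
Here the points $z_i\in X_i$ are chosen so that, for every $l$, the projections of the points $z_i$ with $i\geq l$ are dense in $X_l$.
This is possible because each $X_l$ has a countable base.
The bundle $V_i$ has rank $N_i$.
Put $A_i=A(X_i,V_i)$, and consider the injective unital $*$-homomorphisms
\[
 A_i\to A_{i+1},\qquad a\mapsto a\oplus\big(a(z_i)\otimes1_{L_i}\big).
\]
We regard the $A_i$ as subalgebras of $A=\varinjlim A_i$.
For $l>i$, the image of $a\in A_i$ in $A_l$ has the form
\begin{equation}\label{eq:image}
 a\oplus\bigoplus_{p=i}^{l-1}a_p\otimes1_{L_p},
\end{equation}
where $a_p\in M_{N_p}$ is a constant matrix.

\begin{lemma}\label{lem:simple}
The algebra $A$ is simple and has a unique tracial state.
\end{lemma}
\begin{proof}
A non-zero closed ideal contains a non-zero element $a$ of some $A_i$.
By the choice of the points $z_p$, one of the matrices $a_p$ in \eqref{eq:image} is non-zero for large $l$.
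The image of $a$ in $A_l$ then vanishes nowhere, so it generates $A_l$ as an ideal.
Hence $A$ is simple.

Each $A_l$ has tracial states, so $A$ has one.
The normalised traces of \eqref{eq:image} in two fibres differ by at most $2\|a\|N_i/N_l$.
Every tracial state on $A_l$ is an average of these fibre traces.
Letting $l\to\infty$, we see that any two tracial states on $A$ agree on $a$.
\end{proof}

\begin{lemma}\label{lem:limit-lower}
Let $i,j\geq1$. If $\dim B_i=j(2N_i-2)+1$ and $m_p\geq j$ for all $p\geq i$, then $\cer(A)\geq j+1$.
\end{lemma}
\begin{proof}
Embed $B_i$ in $X_i$ by fixing the other coordinates.
Then $V_i$ restricts to the trivial bundle of rank $N_i$.
Let $u$ be the unitary of Theorem \ref{thm:lower} for $n=N_i$ and $k=j$, and lift it to $\tilde u\in U_0(A_i)$.

Suppose that $\tilde u$ has distance less than $\frac12$ from a product of $j$ exponentials in $A$.
By approximating the exponents, we find that the same holds in $A_l$ for some $l>i$.
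Put $Y=Y_i\times\cdots\times Y_{l-1}$, and embed $B_i\times Y$ in $X_l$ by also fixing points of $B_{i+1},\ldots,B_l$.
By \eqref{eq:image}, the restriction of $\tilde u$ to $B_i\times Y$ is $u\oplus c$, where $c$ acts by constant unitary matrices on the summands of
\[
 E=\bigoplus_{p=i}^{l-1}\C^{N_p}\otimes L_p .
\]
In particular $c\in U_0\big(A(Y,E)\big)$.
Moreover $\eul(E)^j=\prod_pc_1(L_p)^{jN_p}$ is non-zero, because $jN_p\leq m_pN_p$.
This contradicts Theorem \ref{thm:lower}.
\end{proof}

\subsection{The range of the exponential rank}

\begin{thm}\label{thm:simple}
\begin{enumerate}
\item For every integer $k\geq1$, there is a separable simple unital AH algebra $A_{(k)}$ with a unique tracial state such that $k\leq\cer(A_{(k)})\leq k+\varepsilon$.
\item There is a separable simple unital AH algebra $A_{(\infty)}$ with a unique tracial state such that $\cer(A_{(\infty)})=\infty$.
\end{enumerate}
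\end{thm}
\begin{proof}
In both cases, simplicity and uniqueness of the trace follow from Lemma \ref{lem:simple}.

(1) Take $m_i=k-1$ for all $i$. Let $B_1=B^{2k-1}$, and let $B_i$ be a point for $i\geq2$.
The lower bound is trivial for $k=1$.
For $k\geq2$, it is Lemma \ref{lem:limit-lower} with $i=1$ and $j=k-1$.
Since $N_1+\cdots+N_{i-1}=N_i-2$, we have
\[
 \dim X_i=2k-1+2(k-1)(N_i-2)=(k-1)(2N_i-2)+1 .
\]
Proposition \ref{prop:upper} therefore gives $\cer(A_i)\leq k+\varepsilon$ for all $i$.
The union of the groups $U_0(A_i)$ is dense in $U_0(A)$, so $\cer(A)\leq k+\varepsilon$.

(2) Take $m_i=i$ and $\dim B_i=i(2N_i-2)+1$.
Lemma \ref{lem:limit-lower} with $j=i$ gives $\cer(A)\geq i+1$ for every $i$.
\end{proof}

\appendix

\section{Shortening families of paths in \texorpdfstring{$SU(n)$}{SU(n)}}\label{app:Morse}

We give $SU(n)$ the bi-invariant metric defined by $\langle\xi,\eta\rangle=\re\operatorname{Tr}(\xi^*\eta)$.
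Throughout this appendix, $\nu$ is either the operator norm or the spread on $\su(n)$.

\subsection{Invariant functions and logarithms}

Convolving $\nu$ with radial bump functions, we write it as a uniform limit of smooth, convex, conjugation-invariant functions $f$ which satisfy $\langle\nabla f(\xi),\eta\rangle\leq\nu(\eta)$.
We call these \emph{smoothings} of $\nu$.

If $a=e^\xi$ depends smoothly on a parameter, then $a^{-1}\dot a=T_\xi\dot\xi$ with $T_\xi=\int_0^1\Ad(e^{-r\xi})\,dr$.
For any smooth invariant function $f$, the gradient $\nabla f(\xi)$ is fixed by $\Ad(e^{r\xi})$.
Hence
\begin{equation}\label{eq:derivative}
 f(\xi)^{\displaystyle\cdot}=\langle\nabla f(\xi),a^{-1}\dot a\rangle=\langle\nabla f(\xi),\dot aa^{-1}\rangle .
\end{equation}

\begin{lemma}\label{lem:log}
Let $a_t$, $t\in[0,1]$, be a piecewise smooth path in $SU_0(X,V)$ with $a_0=1$.
If $\spr\big(a_t^{-1}\dot a_t(x)\big)\leq\ell<2\pi$ for all $t$ and $x$, then $a_1$ is an exponential in $A(X,V)$.
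\end{lemma}
\begin{proof}
The operator $T_\xi$ is invertible when $\spr(\xi)<2\pi$.
In each fibre, solve $\dot\xi=T_\xi^{-1}(a^{-1}\dot a)$ with $\xi_0=0$, so that $a_t=e^{\xi_t}$.
Applying Eq.\ \eqref{eq:derivative} to the smoothings of $\spr$ gives $\spr(\xi_t)\leq t\ell$.
The solution thus stays in a compact subset of $\{\spr<2\pi\}$ and exists up to $t=1$.
It depends continuously on $x$.
\end{proof}

\subsection{Polygons with a fixed endpoint}

Fix $r_0>0$ so small that $\exp$ embeds $\{\nu\leq r_0\}$ into a geodesically convex ball.
For $g\in SU(n)$ and $q\geq2$, let $\calP_q(g)\subset SU(n)^{q-1}$ be the open set of polygons $(1=g_0,g_1,\ldots,g_{q-1},g_q=g)$ with
\[
 g_{j-1}^{-1}g_j=e^{\xi_j},\qquad \xi_j\in\su(n),\qquad\nu(\xi_j)<r_0 .
\]
The \emph{speed} of a polygon is $S=q\max_j\nu(\xi_j)$.
For $S_1<qr_0$, the set $\{S\leq S_1\}$ is compact.

From now on we fix $d\geq0$ and $L>0$ such that
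\begin{equation}\label{eq:L}
 \nu(\xi)\leq L\quad\text{for every regular }\xi\in\su(n)\text{ with }\ind(\xi)\leq d .
\end{equation}

\begin{lemma}\label{lem:disc}
Suppose that $g$ has distinct eigenvalues. Let $j\leq d$ and $L<L_1\leq S_1<qr_0$.
Let $p\colon B^j\to\calP_q(g)$ be continuous, with $S<S_1$ on $B^j$ and $S<L_1$ on $\partial B^j$.
Then $p$ is the start of a homotopy $B^j\times[0,1]\to\calP_q(g)$ with $S<S_1$ everywhere and $S<L_1$ on $(\partial B^j\times[0,1])\cup(B^j\times\{1\})$.
\end{lemma}
\begin{proof}
Consider a variation $\dot g_i=g_i\eta_i$ with $\eta_0=\eta_q=0$.
By Eq.\ \eqref{eq:derivative}, the derivative of $f(\xi_i)$ is $\langle\nabla f(\xi_i),\eta_i-\eta_{i-1}\rangle$ for every smooth invariant function $f$.
In particular, the negative gradient flow of the energy $\frac12\sum_i\langle\xi_i,\xi_i\rangle$ is given by $\eta_i=\xi_{i+1}-\xi_i$ for $0<i<q$.
Put $\xi_0=\xi_1$ and $\xi_{q+1}=\xi_q$.
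If $f$ is a smoothing of $\nu$, then convexity shows that, along this flow,
\[
 f(\xi_i)^{\displaystyle\cdot}=\big\langle\nabla f(\xi_i),(\xi_{i+1}-\xi_i)+(\xi_{i-1}-\xi_i)\big\rangle\leq f(\xi_{i+1})+f(\xi_{i-1})-2f(\xi_i).
\]
Hence $\max_if(\xi_i)$ is non-increasing, and therefore so is $S$.
In particular, the flow exists for all positive times.

The critical points of the energy are the polygons with $\xi_i=\xi/q$ for all $i$, where $e^\xi=g$.
Such a critical point has $S=\nu(\xi)$.
Its index and nullity are those of the geodesic $e^{t\xi}$ \cite[\S\S15--16]{Milnor}, so it is non-degenerate with index $\ind(\xi)$.
Every flow line stays in a compact set, and thus converges to a critical point.

The stable manifolds of the critical points of index greater than $d$ have codimension greater than $j$.
By transversality, an arbitrarily small homotopy moves $p$ off these manifolds, and it preserves the strict bounds on $S$.
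By \eqref{eq:L}, every point of $p(B^j)$ then flows into the open set $\{S<L_1\}$.
Since $B^j$ is compact and $S$ is non-increasing, all of $p(B^j)$ has done so after a finite time.
Following the flow up to that time completes the homotopy.
\end{proof}

\subsection{Varying endpoints}

\begin{prop}\label{prop:compress}
Assume \eqref{eq:L}, and let $V$ be a bundle of rank $n$ over a complex $X$ of dimension at most $d$.
For every $u\in SU_0(X,V)$ and $\delta>0$, there are continuous sections $\xi_1,\ldots,\xi_q$ of $\su(V)$ with
\[
 u=e^{\xi_1}\cdots e^{\xi_q},\qquad \sup_{x\in X}\nu\big(\xi_j(x)\big)<\frac{L+\delta}q\quad\text{for all }j.
\]
\end{prop}
\begin{proof}
We may assume that $\delta<1$.
The notions of polygon and speed are conjugation-invariant, so they make sense in the fibres of $V$.
Subdividing a path from $1$ to $u$, we obtain a continuous family of polygons from $1$ to $u(x)$.
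Choose $S_0>L$ larger than all their speeds.
Cutting all sides into the same number of equal parts does not change the speed.
We may therefore assume that the number $q$ of sides satisfies $S_0+2<qr_0$.

Put $\eta=\delta/(2d+2)$.
After subdividing $X$, we can choose for each simplex $\Delta$ a unitary trivialisation of $V$ over $\Delta$ and an element $g_\Delta\in SU(n)$ with distinct eigenvalues which is as close as we like to all of $u(\Delta)$.
By uniform continuity, we can thus arrange the following for $x\in\Delta$ and all polygons of speed at most $S_0+1$: replacing the last vertex $u(x)$ by $g_\Delta$, or conversely, changes the speed by less than $\eta$.

We extend our family from $X\times\{0\}$ to $X\times[0,1]$ by induction over the skeleta $X^{(j)}$, in such a way that the polygon at $(x,s)$ ends at $u(x)$ and
\[
 S<S_0+2(j+1)\eta\ \text{ on }X^{(j)}\times[0,1],\qquad S<L+2(j+1)\eta\ \text{ on }X^{(j)}\times\{1\}.
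\]
Let $\Delta$ be a $j$-simplex.
The family is already defined on $F=(\Delta\times\{0\})\cup(\partial\Delta\times[0,1])$, which is a $j$-ball with boundary $\partial\Delta\times\{1\}$.
Replace the last vertex by $g_\Delta$, and apply Lemma \ref{lem:disc} with $S_1=S_0+(2j+1)\eta$ and $L_1=L+(2j+1)\eta$.
There is a homeomorphism $F\times[0,1]\to\Delta\times[0,1]$ which is the inclusion on $F\times\{0\}$ and maps $(\partial F\times[0,1])\cup(F\times\{1\})$ onto $\Delta\times\{1\}$.
Transporting the homotopy by this homeomorphism and restoring the last vertex $u(x)$ gives the required extension over $\Delta\times[0,1]$.

On $X\times\{1\}$ we obtain a family of polygons from $1$ to $u$ with $S<L+\delta$.
Its sides are the required sections $\xi_j$.
\end{proof}

\end{document}
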